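\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\sc Theorem\rm}[section]
\newtheorem{proposition}[theorem]{\sc Proposition\rm}
\newtheorem{lemma}[theorem]{\sc Lemma\rm}
\newtheorem{remark}[theorem]{\sc Remark\rm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\numberwithin{equation}{section}

\begin{document}
\title{On the singularities of minimising maps into round spheres and of first eigenvalue maximisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimising harmonic maps into round spheres of large dimension, and measures which maximise the first Laplace eigenvalue of a closed manifold, are known to be smooth away from a set of codimension seven. We show that in both problems this set can be as irregular as a closed set of that codimension can be. Every compact subset of a codimension seven plane is the singular set of a uniquely minimising map into the round sphere $\bS^n$, for all $n\geq7$, with smooth boundary data and a smooth, nearly Euclidean metric on the domain. Furthermore, for every closed $K\subset\bT^{m-7}$ there is a smooth metric on $\bS^7\times\bT^{m-7}$ whose first eigenvalue has a unique maximising measure, singular exactly on a copy of $K$.
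\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $g$ be a smooth Riemannian metric on the closed unit ball of $\R^m$. We are concerned with the Dirichlet energy
\[
E_g(u)=\frac12\int_{B^m}|du|_g^2\,dv_g
\]
of maps $u\in H^1(B^m;\bS^n)$ into the \emph{round} unit sphere $\bS^n\subset\R^{n+1}$. A map is minimising if it has least energy among the maps with the same trace on $\partial B^m$. Its singular set is the complement of the largest open set on which it is smooth. The question we address is whether this set must resemble a union of submanifolds, or whether it can have gaps and parts of fractional dimension.

The size of the singular set is well understood. Schoen and Uhlenbeck proved that its dimension is at most $m-3$ for any compact target \cite{SU82}, and at most $m-7$ for the target $\bS^n$ with $n\geq10$ \cite{SU84}. The bounds for spheres were improved by Lin and Wang \cite{LW}, and the optimal ones were recently found by Li \cite{Li}. The singular set is rectifiable, by Simon \cite{Si95} for real analytic targets and by Naber and Valtorta \cite{NV} in general. For the target $\bS^2$ and the flat metric much more is true. When $m=4$ the singular set consists locally of finitely many points and H\"older curves (Hardt and Lin \cite{HL}), and in all dimensions its top-dimensional part is a topological manifold (Mi\'skiewicz \cite{Mi}).

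In the opposite direction, Simon \cite{Si23} constructed stable minimal hypersurfaces with arbitrary closed singular sets, for smooth metrics close to the Euclidean one, and Liu \cite{Liu} verified that such examples minimise area. Jiang, Li and Yu \cite{JLY} prescribed singular sets of \emph{stationary} harmonic maps into a smooth target built for the purpose. To our knowledge, the question has remained open for minimisers into round spheres, where the target cannot be adapted to the set.

Our approach rests on an idea of Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ}. For a sphere-valued critical point $u$, the energy difference with \emph{any} competitor is the quadratic form of the scalar operator $-\Delta_g-|du|_g^2$, and this form is analysed by factoring out a positive function (the Hardy decomposition). In \cite{INSZ} that function is a positive component of $u$, and the outcome is a uniqueness theorem. Here the same device provides the estimates for a gluing construction, the minimality of the glued map, and a bound on its spectral index.

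We write the points of $\R^m$ as $(x,y)\in\R^7\times\R^{m-7}$, regard $\bS^7$ as a great sphere in $\bS^n$ for $n\geq7$, and denote the equator map by
\[
u_*(x,y)=\Big(\frac{x}{|x|},0\Big)\in\bS^7 .
\]

\begin{theorem}\label{thm:main}
Let $m\geq8$, let $K\subset B^{m-7}$ be compact, and let $k\in\mathbb N$ and $\eta>0$. There exist a smooth metric $g$ on $\overline{B^m}$ and a map $u\in H^1(B^m;\bS^7)$ with the following properties.
\begin{enumerate}
\item The metric $g$ is within $\eta$ of the Euclidean metric in $C^k$, and is equal to it for $|x|\geq\eta$.
\item The map $u$ is smooth on $\overline{B^m}\setminus(\{0\}\times K)$. At every point of $\{0\}\times K$ it is discontinuous, with tangent map $u_*$.
\item For every $n\geq7$, $u$ is the unique minimiser of $E_g$ among $\bS^n$-valued maps with its boundary data. More precisely, every $w\in H^1(B^m;\bS^n)$ with $w=u$ on $\partial B^m$ satisfies
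\[
E_g(w)-E_g(u)\geq\frac1{100}\int_{B^m}|\nabla(w-u)|^2\,dx\,dy .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By \cite{SU84}, the codimension seven cannot be lowered when $n\geq10$. For these $n$, the Hausdorff dimensions of non-empty singular sets therefore fill exactly the interval $[0,m-7]$. The singular set can also be a convergent sequence, a segment, or a totally disconnected set of positive $\mathcal H^{m-7}$-measure. As all the tangent maps are invariant along $\R^{m-7}$, the manifold structure of the top-dimensional part found in \cite{HL,Mi} has no counterpart for large spheres and smooth metrics.
\end{remark}

\noindent{\bf First eigenvalue problem}. Round spheres and arbitrary smooth domain metrics are forced on us in spectral optimisation. Let $(M,g)$ be a closed connected manifold of dimension $m$. For a non-zero measure $\mu$ with a non-negative density in $L^1(M)$, set
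\[
\lambda_1(\mu)=\inf\Big\{\int_M|df|_g^2\,dv_g:\ f\in C^\infty(M),\ \int_Mf\,d\mu=0,\ \int_Mf^2\,d\mu=1\Big\},
\]
and consider
\be\label{eq:V1}
\mathcal V_1(M,g)=\sup_\mu\ \lambda_1(\mu)\,\mu(M).
\ee
For $m=2$ this is the maximisation of the first eigenvalue in a conformal class. Karpukhin and Stern \cite{KS} proved that for $3\leq m\leq5$ the supremum is attained by the energy density of a smooth harmonic map into a sphere. Vinokurov \cite{Vi} obtained maximisers in all dimensions and for all eigenvalues, smooth outside a closed set of dimension at most $m-7$. He also gave singular examples on $\bS^m$. These concern the eigenvalues $\lambda_j$ with $j\geq2$, and their singular sets are great spheres. Our second result shows that singularities occur for the first eigenvalue in every dimension $m\geq7$, and that they can form any closed set.

\begin{theorem}\label{thm:eig}
Let $m\geq7$, let $K$ be a closed subset of the torus $\bT^{m-7}$ (a point if $m=7$), and let $o\in\bS^7$. There is a smooth metric $g$ on $M=\bS^7\times\bT^{m-7}$ such that:
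\begin{enumerate}
\item Problem \eqref{eq:V1} has exactly one maximiser, up to a constant factor.
\item The density of this maximiser is smooth and positive outside $\{o\}\times K$, and is unbounded near every point of $\{o\}\times K$.
\end{enumerate}
\end{theorem}

The metrics in both theorems are $C^\infty$ but not real analytic. We make no claim about analytic metrics, in particular the Euclidean one, or about the targets $\bS^n$ with $n\leq6$.

\bigskip
\noindent{\bf The ``escaping'' phenomenon and the construction}. The general scheme is that of Simon \cite{Si23}: solve the Euclidean equation exactly in a thin region which pinches off along $K$, cut off, and absorb the error into the metric. A round target raises the following issues.

\smallskip
{\bf i)} The singularity of $u_*$ is removed by letting the map escape from the equator in the direction $e_8$. Simon's hypersurfaces lie on one side of a cone and coincide with it on an open set. Neither feature is possible here, whatever the metric. If $u\cdot e_8\geq0$, then this component is superharmonic, so either it vanishes identically or $u$ is smooth (see \cite{INSZ}). If it vanishes on an open set, it vanishes everywhere by unique continuation. We therefore first replace $u_*$ by a singular harmonic map whose last component changes sign and tends to zero at the singularity.

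\smallskip
{\bf ii)} Away from $K$ we insert a smooth escaping map at an extremely small scale $\lambda(y)$; compare Sz\'ekelyhidi \cite{Sz} for minimal hypersurfaces. The Hardy decomposition with respect to its positive component yields a barrier for the whole linearised system, uniformly as $\lambda\to0$.

\smallskip
{\bf iii)} One metric has to correct all the equations of the system. We impose the symmetry $O(3)\times O(4)$, under which this can be done by an explicit formula wherever the last component has no degenerate zero. The sign-changing component from {\bf i)} has this property.

\medskip
Section \ref{sec:blocks} collects the ingredients. The gluing and the proof of Theorem \ref{thm:main} occupy Section \ref{sec:glue}, and Theorem \ref{thm:eig} is proved in Section \ref{sec:eig}. The Appendix contains the estimates for the escaping map.

\section{The Hardy decomposition and the building blocks}\label{sec:blocks}

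The symbols $\nabla$, $\dv$ and $\Delta$ refer to a background metric $g_0$, which is flat except in Lemma \ref{lem:metric} and Section \ref{sec:eig}. A smooth field $A$ of positive definite symmetric endomorphisms defines the metric
\be\label{eq:gA}
g=(\det A)^{\frac1{m-2}}\,g_0(A^{-1}\cdot,\cdot),\qquad\text{for which}\quad |df|_g^2\,dv_g=A\nabla f\cdot\nabla f\,dv_{g_0}.
\ee
A sphere-valued map $u$ is harmonic for $g$ if and only if
\be\label{eq:HM}
-\dv(A\nabla u)=V_u\,u,\qquad V_u:=A\nabla u\cdot\nabla u .
\ee
Let $u$ be a weak solution, and let $\zeta\in H^1_0$ satisfy $|u+\zeta|=1$. Testing \eqref{eq:HM} with $\zeta$ and using $2u\cdot\zeta=-|\zeta|^2$ gives, as in \cite[Section 5]{INSZ},
\be\label{eq:diff}
2E_g(u+\zeta)-2E_g(u)=\int\big[A\nabla\zeta\cdot\nabla\zeta-V_u|\zeta|^2\big]\,dv_{g_0}=:Q(\zeta).
\ee
Set $r=|x|$ and $\omega=x/r$. Factoring out $r^{-5/2}$ gives the Hardy inequality in $\R^7$:
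\be\label{eq:Hardy}
\int|\nabla_x\zeta|^2-\frac{25}4\int\frac{|\zeta|^2}{r^2}=\int r^{-5}|\nabla_x(r^{5/2}\zeta)|^2\geq0
\ee
for compactly supported $\zeta\in H^1$. Note that $r^2|\nabla u_*|^2=6<25/4$.

\medskip
\noindent{\bf Perturbations}. Let $\cT(v)=\Delta v+|\nabla v|^2v$ be the tension field of a smooth $\bS^7$-valued map $v$, and let $P$ be the orthogonal projection onto $v^\perp$. For $\xi\perp v$ with $|\xi|<1$, put $c=(1-|\xi|^2)^{1/2}$ and $v^\xi=cv+\xi$. Then
\[
P\,\cT(v^\xi)=c\,\cT(v)+2\nabla c\cdot\nabla v+P\Delta\xi+|\nabla v^\xi|^2\xi .
\]
As $P$ is injective on $(v^\xi)^\perp$, the map $v^\xi$ is harmonic if and only if
\be\label{eq:pert}
L_v\xi=\cT(v)+N_v(\xi),
\ee
where
\begin{align*}
L_v\xi&=-P\Delta\xi-|\nabla v|^2\xi=-\Delta\xi-(2\nabla v\cdot\nabla\xi+\Delta v\cdot\xi)v-|\nabla v|^2\xi,\\
N_v(\xi)&=(c-1)\cT(v)+2\nabla c\cdot\nabla v+(|\nabla v^\xi|^2-|\nabla v|^2)\xi .
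\end{align*}
Given a length scale $\rho$, we use the pointwise notation $|f|_j=\sum_{i\leq j}\rho^i|\nabla^if|$. Suppose that $|v|_2\leq C$. Since $\rho^2N_v$ is a smooth function of $(\xi,\rho\nabla\xi)$ which vanishes to second order at zero,
\be\label{eq:quad}
|N_v(\xi)-N_v(\tilde\xi)|\leq C\rho^{-2}\big(|\xi|_1+|\tilde\xi|_1\big)|\xi-\tilde\xi|_1\qquad\text{if }|\xi|_1,|\tilde\xi|_1\leq\tfrac12 .
\ee
If $|v|_2\leq C$ on a ball $\mathcal B$ of radius $\rho/10$, interior $W^{2,p}$ estimates give, at the centre of $\mathcal B$,
\be\label{eq:int}
|\xi|_1\leq C\Big(\frac1{|\mathcal B|}\int_{\mathcal B}|\xi|^2\Big)^{1/2}+C\rho^2\sup_{\mathcal B}|L_v\xi| .
\ee

\medskip
\noindent{\bf Symmetry}. Write $x=(x',x'')\in\R^3\times\R^4$. The group $G=O(3)\times O(4)$ acts on $x$ and on the first seven coordinates of $\R^8$. A map is \emph{equivariant} if it commutes with these actions. The function
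\[
Y(\omega)=4|\omega'|^2-3|\omega''|^2
\]
is $G$-invariant and satisfies $-\Delta_{\bS^6}Y=14Y$. Moreover, $Y$ and $\nabla Y$ have no common zero. Let $\beta\in(1,2)$ be the positive root of $\beta(\beta+5)=8$. Then
\be\label{eq:Y}
L_{u_*}(r^\beta Ye_8)=0,\qquad|\nabla(r^\beta Y)|\geq C^{-1}r^{\beta-1}.
\ee

The first building block is the classical escaping map of \cite{JK,SU84}. The estimates below are proved in the Appendix.

\begin{lemma}\label{lem:U}
There is a smooth harmonic map $U(x)=(\sin\theta(r)\,\omega,\cos\theta(r))$ from $\R^7$ to $\bS^7$, with $\theta(0)=0$ and $0<\theta<\pi/2$ for $r>0$, such that
\[
\cos\theta\asymp\frac1{1+r^2},\qquad\sin\theta\asymp\frac r{1+r},\qquad0\leq r\theta'\leq2\sin\theta\cos\theta,\qquad r^2|\theta''|\leq C\cos\theta .
\]
In particular $r^2|\nabla U|^2=r^2\theta'^2+6\sin^2\theta\leq6$.
\end{lemma}

The second one is a singular perturbation of the equator map. We obtain it by the method that Caffarelli, Hardt and Simon \cite{CHS} used for minimal cones.

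\begin{lemma}\label{lem:ueps}
There is $\nu\in(\beta,2\beta)$ such that, for every small $\eps>0$, there is a smooth equivariant harmonic map $u_\eps:\overline{B^7}\setminus\{0\}\to\bS^7$ with
\be\label{eq:ueps}
|\nabla^j(u_\eps-u_*-\eps r^\beta Ye_8)|\leq C_j\,\eps^2r^{\nu-j}\qquad\text{for all }j\geq0 .
\ee
\end{lemma}

\begin{proof}
We work in $\R^7\setminus\{0\}$ with $\rho=r$. In the variable $t=\log r$,
\[
r^2L_{u_*}=-(\partial_t+\tfrac52)^2+\mathcal J,\qquad\mathcal J=-P\Delta_{\bS^6}+\tfrac14 .
\]
The operator $\mathcal J$ is elliptic and self-adjoint on the sections of $u_*^\perp$ over $\bS^6$. Its eigenvalues are $\kappa_i^2$, with $\frac12\leq\kappa_i\to\infty$. Choose $\nu\in(\beta,2\beta)$ such that $\alpha=\nu+\frac52$ is at distance $d_0>0$ from $\{\kappa_i\}$. The operator $-(\partial_t+\alpha)^2+\kappa_i^2$ has the fundamental solution
\[
\frac{e^{-\alpha t-\kappa_i|t|}}{2\kappa_i}\quad\text{if }\kappa_i>\alpha,\qquad-e^{-\alpha t}\,\frac{\sinh\kappa_it}{\kappa_i}\,{\bf 1}_{t>0}\quad\text{if }\kappa_i<\alpha,
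\]
which is bounded by $e^{-d_0|t|}$ in both cases. Convolution with these kernels, eigenspace by eigenspace, is therefore bounded on $L^\infty(\R;L^2(\bS^6))$. Together with \eqref{eq:int}, this gives a linear right inverse $\mathcal G$ of $L_{u_*}$ which commutes with $G$ and satisfies
\[
\|\mathcal Gf\|:=\sup r^{-\nu}|\mathcal Gf|_1\leq C\sup r^{2-\nu}|f| .
\]
By \eqref{eq:quad} and $\beta<\nu<2\beta$, the map
\[
\zeta\mapsto\mathcal G\big({\bf 1}_{r<2}\,N_{u_*}(\eps r^\beta Ye_8+\zeta)\big)
\]
is, for small $\eps$, a contraction on the set of equivariant $C^1$ sections with $\|\zeta\|\leq\eps$. Its fixed point satisfies $\|\zeta\|\leq C\eps^2$. Let $\xi=\eps r^\beta Ye_8+\zeta$. By \eqref{eq:pert} and \eqref{eq:Y}, $u_\eps=u_*^\xi$ is harmonic for $0<r<2$. Schauder estimates for $L_{u_*}\zeta=N_{u_*}(\xi)$ on dyadic annuli give $|\zeta|_j\leq C_j\eps^2r^\nu$ for $r\leq1$, by induction on $j$. Since also $|c-1|_j\leq C_j\eps^2r^{2\beta}$, we obtain \eqref{eq:ueps}.
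\end{proof}

We turn to the correction of the metric. A smooth equivariant map $F$ into $\R^8$ has the form
\be\label{eq:div}
F=(F',F'',F_8)=(f'x',f''x'',F_8),
\ee
with smooth invariant functions $f',f'',F_8$. Indeed, $F'$ is fixed by the stabiliser of $x'$ in $O(3)$, so it is parallel to $x'$. We have $f'=F'\cdot x'/|x'|^2$ where $|x'|\geq r/10$, and $f'=\int_0^1\partial_1F_1(tx_1,x_2,\dots)\,dt$ elsewhere. The same applies to $f''$. These formulas also show that
\be\label{eq:divest}
r^{j+1}\big(|\nabla^jf'|+|\nabla^jf''|\big)\leq C_j\sum_{i\leq j+1}r^i\sup|\nabla^iF|,
\ee
where the supremum is over the ball of radius $r/10$ about the given point.

Let $X_{ij}=x_i\partial_j-x_j\partial_i$, and define the non-negative symmetric endomorphisms
\[
\Theta'=\frac12\sum_{1\leq i<j\leq3}X_{ij}\otimes X_{ij},\qquad\Theta''=\frac13\sum_{4\leq i<j\leq7}X_{ij}\otimes X_{ij}.
\]
If $g_0$ is $G$-invariant, the fields $X_{ij}$ are divergence free. Hence, for invariant $b$,
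\be\label{eq:Cas}
\dv(b\,\Theta'\nabla f)=\frac b2\,\Delta_{\bS^2}f,\qquad\dv(b\,\Theta''\nabla f)=\frac b3\,\Delta_{\bS^3}f,
\ee
where $\Delta_{\bS^2}$ and $\Delta_{\bS^3}$ act on the angular parts of $x'$ and $x''$.

\begin{lemma}\label{lem:metric}
Let $g_0$ be an invariant metric and $V_0$ a smooth invariant function on an invariant open subset of $\{r>0\}$. Let $u=(u',u'',\Phi)=(q'x',q''x'',\Phi)$ be a smooth equivariant $\bS^7$-valued map on this set, with $q',q''>0$ and $\Phi^2+|\nabla\Phi|^2>0$. Define
\[
s=\frac{\Delta\Phi+V_0\Phi}{\Phi^2+|\nabla\Phi|^2},\qquad\sigma=-s\Phi,\qquad V=V_0+\nabla s\cdot\nabla\Phi-s\Phi .
\]
Then there are smooth invariant functions $b',b''$ such that
\be\label{eq:b}
\Delta u+\nabla\sigma\cdot\nabla u+Vu=(b'u',b''u'',0),
\ee
and $u$ solves \eqref{eq:HM} with $A=e^\sigma(I+b'\Theta'+b''\Theta'')$. On any open set where $\Delta u+V_0u=0$, we have $A=I$.
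\end{lemma}

\begin{proof}
The last component of the left hand side of \eqref{eq:b} equals $\Delta\Phi+V_0\Phi-s(|\nabla\Phi|^2+\Phi^2)=0$. Thus \eqref{eq:b} follows from \eqref{eq:div} and $q',q''>0$. Since $\Delta_{\bS^2}u=-2(u',0,0)$ and $\Delta_{\bS^3}u=-3(0,u'',0)$, \eqref{eq:Cas} and \eqref{eq:b} give $-\dv(A\nabla u)=e^\sigma Vu$. The scalar product with $u$ shows that $e^\sigma V=V_u$. On an open set where $\Delta u+V_0u=0$, the functions $s,\sigma,b',b''$ all vanish.
\end{proof}

\section{Prescribing the singular set. Proof of Theorem \ref{thm:main}}\label{sec:glue}

Both theorems will be deduced from the next result. For a solution of \eqref{eq:HM}, let $\Gamma_u$ be the $8\times8$ matrix $(A\nabla u_i\cdot\nabla u_j)$. Its trace is $V_u$.

\begin{proposition}\label{prop:glue}
Let $\bT$ be a flat torus of dimension $m-7\geq0$ and let $K\subset\bT$ be closed. Set $Z=\overline{B^7}\times\bT$ and $\Sigma=\{0\}\times K$. Fix a small $\eps>0$. For every sufficiently small $\tau>0$ there are a smooth positive definite field $A$ on $Z$ and a weak solution $u\in H^1(Z;\bS^7)$ of \eqref{eq:HM} such that:
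\begin{enumerate}
\item $A=I$ and $u(x,y)=u_\eps(x)$ for $r\geq\tau$, and $A\to I$ in $C^\infty(Z)$ as $\tau\to0$.
\item $u$ is smooth on $Z\setminus\Sigma$, and $u(x,y)=u_\eps(x)$ for $r>\dist(y,K)^3$.
\item On $Z\setminus\Sigma$ we have $r^2V_u\leq6+C\eps$, with $C$ depending only on $m$, and the largest eigenvalue of $\Gamma_u$ is strictly less than $V_u/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof has six steps. In Steps 1--4 we construct a smooth Euclidean harmonic map in a thin neighbourhood of $\{0\}\times(\bT\setminus K)$. The constants in these steps depend only on $m$ and on the indices displayed. In Step 5 we attach this map to $u_\eps$ and correct the metric, and in Step 6 we check the conclusions.

We fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and write $\Pi(z)=z/|z|$.

\medskip
\noindent{\it Step 1: The two scales.}
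Choose a smooth $h_0:\bT\to[0,1]$ with zero set $K$ and $|\nabla h_0|+|\nabla^2h_0|\leq1$. Set
\[
h=\tau^2h_0^3,\qquad\lambda=\exp\Big(-\frac1{\tau h_0}\Big)\quad\text{on }\bT\setminus K .
\]
Direct differentiation, together with $(\tau h_0)^3\leq h$, gives
\be\label{eq:scales}
h^j\big(|\nabla^j\log\lambda|+|\nabla^j\log h|\big)\leq C\tau\quad(j=1,2),\qquad\lambda\leq C_Nh^N\quad(N\geq1).
\ee
In particular $\lambda\leq h/8$ for small $\tau$. We define
\[
D_j=\{(x,y):y\notin K,\ r<jh(y)\},\qquad\rho=(r^2+\lambda^2)^{1/2},\qquad\delta=\rho/h,
\]
and use this $\rho$ in the notation $|\cdot|_j$. On $D_4$ we have $\delta\leq5$. By \eqref{eq:scales}, the ball of radius $\rho/10$ about a point of $D_3$ lies in $D_4$, and $h,\lambda,\rho$ vary on it by bounded factors.

\medskip
\noindent{\it Step 2: An approximate solution.}
On $D_4$ let
\[
U_\lambda(x,y)=U\Big(\frac x{\lambda(y)}\Big),\qquad\phi=U_\lambda\cdot e_8\asymp\frac{\lambda^2}{\rho^2},\qquad w=\chi\Big(\frac r\lambda\Big)(u_\eps-u_*),
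\]
and put $v=\Pi(U_\lambda+w)$. By Lemma \ref{lem:U} and \eqref{eq:scales}, we have $|U_\lambda|_2\leq C$ and
\be\label{eq:Uy}
h|\nabla_yU_\lambda|+h^2|\nabla_y^2U_\lambda|\leq C\tau\phi,\qquad|U_\lambda-u_*|_2\leq C\phi\quad\text{for }r\geq\lambda .
\ee
By \eqref{eq:ueps}, $\beta>1$ and $h\leq\tau$, we have $|w|_2\leq C\rho\leq C\tau\delta$. So $v$ is smooth and equivariant, $|v|_2\leq C$, and
\be\label{eq:gradv}
\rho\,|\nabla v-\nabla_xU_\lambda|+\rho^2\big||\nabla v|^2-|\nabla_xU_\lambda|^2\big|\leq C\tau\delta .
\ee
We claim that
\be\label{eq:error}
\rho^2|\cT(v)|\leq C\tau\delta\phi\qquad\text{in }D_4 .
\ee
As $U_\lambda$ is harmonic in $x$, \eqref{eq:Uy} gives this bound for $\cT(U_\lambda)$. For $r\leq2\lambda$ the claim follows, because $\phi$ is bounded below there and $\rho^2|\cT(v)-\cT(U_\lambda)|\leq C|w|_2$.

For $r>2\lambda$, put $z=U_\lambda-u_*$ and $\mathcal F(f)=\rho^2\cT(\Pi(f))$. This is a smooth function of $(f,\rho\nabla f,\rho^2\nabla^2f)$ for $f\neq0$. Since $u_*\cdot U_\lambda\geq0$, we have $|u_*+t_1z+t_2w|\geq1/2$ for $t_1,t_2\in[0,1]$. Therefore
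\[
|\mathcal F(u_*+z+w)-\mathcal F(u_*+z)-\mathcal F(u_*+w)+\mathcal F(u_*)|\leq C|z|_2|w|_2\leq C\tau\delta\phi .
\]
The last two terms on the left vanish, as $u_*+w=u_\eps$ and $u_*$ are harmonic. This proves \eqref{eq:error}.

\medskip
\noindent{\it Step 3: A barrier from the Hardy decomposition.}
Let
\[
\Lambda=\frac\phi{\rho^2}\Big(\delta+\frac\lambda\rho\Big).
\]
We construct $W\in C^2(D_4)$ such that
\be\label{eq:W}
W\asymp\phi,\qquad-\Delta W-|\nabla v|^2W\geq\tfrac12\Lambda .
\ee
The positive component $\phi$ of $U_\lambda$ is annihilated by $H=-\Delta_x-|\nabla_xU_\lambda|^2$. Hence, for any function $p$,
\be\label{eq:dec}
H(\phi p)=-\phi^{-1}\dv_x(\phi^2\nabla_xp).
\ee
For $j=1,3$, define $p_j$ on $[0,\infty)$ by
\[
p_j(0)=0,\qquad p_j'(t)=\frac1{t^6\cos^2\theta(t)}\int_0^t\frac{s^6\cos^2\theta(s)}{(1+s^2)^{j/2}}\,ds .
\]
As $s^6\cos^2\theta(s)\asymp s^2$ for $s\geq1$, the function $p_1'$ is bounded and $p_3'=O(t^{-2}\log t)$ at infinity. Differentiating once more and using Lemma \ref{lem:U}, we find
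\be\label{eq:pj}
p_1+tp_1'+t^2|p_1''|\leq Ct,\qquad p_3+tp_3'+t^2|p_3''|\leq C .
\ee
Let $p=\frac\lambda h\,p_1(r/\lambda)+p_3(r/\lambda)$. Then $0\leq p\leq C_0$ on $D_4$ for a constant $C_0$, and \eqref{eq:dec} gives $H(\phi p)=-\Lambda$. So $W=\phi\,(2C_0-p)$ satisfies $W\asymp\phi$ and $HW=\Lambda$. By \eqref{eq:scales}, \eqref{eq:Uy}, \eqref{eq:gradv} and \eqref{eq:pj},
\[
|\Delta_yW|+\big||\nabla v|^2-|\nabla_xU_\lambda|^2\big|\,W\leq C\tau\frac\phi{h^2}+C\tau\delta\frac\phi{\rho^2}\leq C\tau\Lambda .
\]
Thus \eqref{eq:W} holds for small $\tau$.

\medskip
\noindent{\it Step 4: An exact solution in $D_3$.}
By \eqref{eq:gradv} and Lemma \ref{lem:U}, $r^2|\nabla v|^2\leq6+C\tau$. By \eqref{eq:Hardy}, the form
\[
\int_{D_4}\big[|\nabla\xi|^2-|\nabla v|^2|\xi|^2\big]
\]
is then coercive on $H^1_0(D_4)$, for scalar and for vector functions. On sections of $v^\perp$ it is the form of $L_v$.

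Let $f\perp v$ be measurable with $|f|\leq\Lambda$. Then $rf\in L^2(D_4)$. By \eqref{eq:Hardy} and the Lax--Milgram lemma, $L_v\xi=f$ has a unique solution $\xi=\mathcal G_vf$ in the $H^1$-closure of the compactly supported sections of $v^\perp$. The operator $\mathcal G_v$ is linear and commutes with $G$. We claim that
\be\label{eq:lin}
|\mathcal G_vf|_1\leq C\phi\qquad\text{in }D_3 .
\ee
Indeed, $\xi$ is the $H^1$-limit of the solutions $\xi_i$ of the Dirichlet problems on an exhaustion of $D_4$ by smooth open sets $\Omega_i\Subset D_4$. Since $\xi_i\cdot P\Delta\xi_i=\xi_i\cdot\Delta\xi_i$, Kato's inequality gives
\[
-\Delta|\xi_i|-|\nabla v|^2|\xi_i|\leq\Lambda\qquad\text{in }\Omega_i .
\]
Subtract twice the inequality in \eqref{eq:W} and test with $(|\xi_i|-2W)^+\in H^1_0(\Omega_i)$. Coercivity yields $|\xi_i|\leq2W$. Hence $|\xi|\leq C\phi$ in $D_4$, and \eqref{eq:lin} follows from \eqref{eq:int} and $\rho^2\Lambda\leq6\phi$.

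Now consider the map
\[
\xi\mapsto\mathcal G_v\big({\bf 1}_{D_3}(\cT(v)+N_v(\xi))\big)
\]
on equivariant $C^1$ sections of $v^\perp$ over $D_3$, with the norm $\|\xi\|=\sup_{D_3}|\xi|_1/\phi$. We have $|\cT(v)|\leq C\tau\Lambda$ by \eqref{eq:error}. We also have $\rho^{-2}\phi^2\leq C\Lambda$, because $\phi\leq C\lambda/\rho$. By \eqref{eq:quad} and \eqref{eq:lin}, the map is a contraction of a ball $\{\|\xi\|\leq C\tau\}$ when $\tau$ is small. Let $\xi$ be its fixed point. By \eqref{eq:pert} and elliptic regularity, $\tilde u=v^\xi$ is a smooth equivariant harmonic map in $D_3$, and
\be\label{eq:gradut}
\rho\,|\nabla\tilde u-\nabla_xU_\lambda|\leq C\tau .
\ee

For $h/4\leq r<3h$ we have $v=\Pi(u_\eps+U_\lambda-u_*)$, so $|\tilde u-u_\eps|\leq C\phi\leq C\lambda^2/h^2$. In this region $\tilde u$ and $u_\eps$ are harmonic with gradients bounded by $C/h$. After rescaling by $h$, all their derivatives are therefore bounded in the interior, and their difference solves a homogeneous linear elliptic system with coefficients bounded in every $C^j$. Interior estimates and \eqref{eq:scales} give
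\be\label{eq:flat}
|\nabla^j(\tilde u-u_\eps)|\leq C_{j,N}\,h^N\qquad\text{for }\tfrac12h\leq r\leq\tfrac52h\text{ and all }j,N .
\ee

\medskip
\noindent{\it Step 5: Cutting off and correcting the metric.}
In this step the constants may depend on $\eps$ and $h_0$, but not on $\tau$. Define
\[
u=\Pi\big((1-\chi(r/h))\,\tilde u+\chi(r/h)\,u_\eps\big)\ \text{ in }D_3,\qquad u=u_\eps\ \text{ in }Z\setminus(D_3\cup\Sigma).
\]
This map is smooth and equivariant on $Z\setminus\Sigma$. It is harmonic outside the shell
\[
S=\{(x,y):y\notin K,\ h(y)\leq r\leq2h(y)\},
\]
which is relatively closed in $Z\setminus\Sigma$.

Call a smooth function $f$ on $Z\setminus\Sigma$ \emph{negligible} if it vanishes outside $S$ and $|\nabla^jf|\leq C_{j,N}h^N$ for all $j,N$. We have $h\leq\tau^2\min\{1,\dist(y,K)^3\}$. A negligible function therefore extends by zero to a smooth function on $Z$, which tends to zero in $C^\infty(Z)$ as $\tau\to0$. Negligibility is preserved under multiplication by a function each of whose derivatives is bounded on $S$ by some power of $1/h$.

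The $j$-th derivatives of $\chi(r/h)$ are $O(h^{-j})$. Hence \eqref{eq:flat} also holds for $u-u_\eps$, and $\cT(u)$ is negligible. Write $u=(q'x',q''x'',\Phi)$. By \eqref{eq:Y}, \eqref{eq:ueps}, and \eqref{eq:divest} applied to $u-u_*$, we have on $S$, for small $\tau$,
\[
|\nabla\Phi|\geq C^{-1}h^{\beta-1},\qquad q',q''\geq\frac1{2r},\qquad|\nabla^ju|+h|\nabla^jq'|+h|\nabla^jq''|\leq C_jh^{-j}.
\]
We apply Lemma \ref{lem:metric} in a neighbourhood of $S$, with $V_0=|\nabla u|^2$. The numerator of $s$ is $\cT(u)\cdot e_8$, so $s$, $\sigma$ and $V-V_0$ are negligible. The left hand side of \eqref{eq:b} equals
\[
\cT(u)+\nabla\sigma\cdot\nabla u+(V-V_0)u,
\]
so it is negligible too. By \eqref{eq:divest}, so are $b'$ and $b''$, and hence $A-I$. Extended by $I$, the field $A$ is thus smooth on $Z$ and tends to $I$ in $C^\infty(Z)$. It is positive definite for small $\tau$, and $u$ solves \eqref{eq:HM} in $Z\setminus\Sigma$.

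\medskip
\noindent{\it Step 6: Conclusion.}
Points 1 and 2 hold by construction. In $D_1$ we have $u=\tilde u$, so \eqref{eq:gradut} applies; also $\rho|\nabla_xU_\lambda|\asymp1$ by Lemma \ref{lem:U}. Outside $D_1$, \eqref{eq:ueps} and \eqref{eq:flat} give $r|\nabla u-\nabla u_*|\leq C\eps$ for small $\tau$, with $C$ depending only on $m$. So for small $\tau$ the gradient of $u$ agrees, up to a relative error $C\eps$, with $\nabla_xU_\lambda$ or with $\nabla u_*$. As $A\to I$, this gives $r^2V_u\leq6+C\eps$.

The non-zero eigenvalues of $(\nabla U_i\cdot\nabla U_j)$ are $r^{-2}\sin^2\theta$, six times, and $\theta'^2\leq4r^{-2}\sin^2\theta$. Each is at most $2/5$ of the trace. For $u_*$ the ratio is $1/6$. Point 3 follows when $\eps$ is small.

Finally, $|\nabla u|\leq C/r$, so $u\in H^1(Z)$. Multiplying a test function by $\chi(r/t)$ produces an error $O(t^5)$ in the weak form of \eqref{eq:HM}. Letting $t\to0$ shows that $u$ is a weak solution across $\Sigma$.
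\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We regard $\overline{B^m}$ as a subset of $\overline{B^7}\times\bT$, where $\bT=(\R/4\mathbb Z)^{m-7}$. Take $u$ and $A$ from Proposition \ref{prop:glue}, and define $g$ by \eqref{eq:gA}. Point 1 of the theorem holds for small $\tau$.

By point 2 of the proposition and \eqref{eq:ueps}, the blow-ups of $u$ at a point of $\{0\}\times K$ converge to $u_*$, locally uniformly in $\{x\neq0\}$. This gives point 2 of the theorem.

Let $w$ be as in point 3 and let $\zeta=w-u$. By \eqref{eq:diff}, \eqref{eq:Hardy} and point 3 of the proposition,
\[
2E_g(w)-2E_g(u)=Q(\zeta)\geq\Big(1-\|A-I\|_{L^\infty}-\frac4{25}(6+C\eps)\Big)\int_{B^m}|\nabla\zeta|^2 .
\]
The factor in brackets is at least $1/50$ if we choose first $\eps$ and then $\tau$ small.
\end{proof}

\section{First eigenvalue problem. Proof of Theorem \ref{thm:eig}}\label{sec:eig}

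We join two copies of $Z$ along a thin neck, in such a way that the form $Q$ has only one negative direction. A conformal argument then shows that the energy density of the resulting map is the only maximiser.

\begin{proof}[Proof of Theorem \ref{thm:eig}]
There are four steps.

\medskip
\noindent{\it Step 1: A linear model on $\bS^7$.}
Let $d\in(0,1/4)$. We give $\bS^7$ the metric $dr^2+a(r)^2g_{\bS^6}$, where $r\in[0,2]$ is the distance from $o$. The function $a$ is smooth and satisfies
\[
a(2-r)=a(r),\qquad a(r)=r\ \text{ on }[0,1-d],\qquad\tfrac12\leq a\leq1\ \text{ on }[1-d,1].
\]
The map $u_*=(\omega,0)$ solves $\Delta u_*+6a^{-2}u_*=0$ away from the two poles.

Let $\psi_0$ be the solution of $(a^6\psi_0')'=8a^4\psi_0$ which equals $r^\beta$ on $(0,1-d]$. It is increasing, and bounded on $(0,1]$ independently of $d$. Take a smooth non-increasing function $\chi_0$ with $\chi_0=1$ on $[0,1-d]$ and $\chi_0=0$ near $1$. Put $\psi(r)=\int_0^r\chi_0\psi_0'$ for $r\leq1$, and $\psi(2-r)=\psi(r)$. On $(0,1]$ we have $\chi_0\psi_0\leq\psi\leq\psi_0$, and so $(a^6\psi')'\leq8a^4\chi_0\psi_0\leq8a^4\psi$. Consequently the function
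\[
V_1:=\frac8{a^2}-\frac{(a^6\psi')'}{a^6\psi}
\]
is smooth, non-negative and supported in $[1-d,1+d]$. By its definition,
\be\label{eq:psi}
\Delta(\psi Y)+(6a^{-2}+V_1)\,\psi Y=0 .
\ee
Integrating the identity $V_1\psi a^6=8a^4\psi-(a^6\psi')'$ and using $\psi\geq(3/4)^\beta$ on $[1-d,1]$, we also get
\be\label{eq:mass}
\int_{1-d}^1(6a^{-2}+V_1)\,a^6\,dr\leq C,\qquad\text{with $C$ independent of $d$}.
\ee
Define
\[
A_0=I+V_1(\Theta'+\Theta''),\qquad Q_0(f)=\int\big[A_0\nabla f\cdot\nabla f-(6a^{-2}+V_1)f^2\big].
\]
By \eqref{eq:Hardy} and a partition of unity,
\be\label{eq:Gar}
\int a^{-2}f^2\leq C\|f\|_{H^1}^2,\qquad Q_0(f)\geq C^{-1}\|f\|_{H^1}^2-C\|f\|_{L^2}^2,
\ee
where now $C$ may depend on $d$. So $Q_0$ is a closed form on $H^1(\bS^7)$ with discrete spectrum.

\medskip
\noindent{\it Step 2: For small $d$, the form $Q_0$ has at most nine non-positive eigenvalues.}
The form splits over the $G$-invariant functions and their orthogonal complement.

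If $f$ lies in the complement, it has mean zero on almost every orbit of $G$. The operator $-\frac12\Delta_{\bS^2}-\frac13\Delta_{\bS^3}$ is at least $1$ on such functions. By \eqref{eq:Cas} and $V_1\geq0$,
\[
Q_0(f)\geq\int\big[|\partial_rf|^2+a^{-2}(|\nabla_\omega f|^2-6f^2)\big]\geq0 .
\]
Equality forces $f$ to be a linear combination of $\omega_1,\dots,\omega_7$. This accounts for at most seven eigenvalues.

The invariant functions on $\bS^6$ are the functions of $|\omega'|^2$. Their space is spanned by one spherical harmonic $Y_j$ of each even degree $j$, and $Y_2=Y$. Up to a positive factor,
\[
Q_0(f(r)Y_j)=\int_0^2\Big[f'^2+\Big(\frac{j(j+5)-6}{a^2}-V_1\Big)f^2\Big]a^6\,dr .
\]
For $j=2$ we use the Hardy decomposition with the positive solution $\psi$. If $f$ has compact support in $(0,2)$, the integral equals $\int_0^2\psi^2|(f/\psi)'|^2a^6\,dr$. In general it is at least this quantity, by density and Fatou's lemma. So it is non-negative, and can vanish only on multiples of $\psi$. It follows that the integral is positive for $j\geq4$ and $f\neq0$.

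For $j=0$, suppose that $f(1)=0$. Factoring out $r^{-2}$ gives
\[
\int_0^{1-d}\Big[f'^2-\frac6{r^2}f^2\Big]r^6\,dr=\int_0^{1-d}\Big(f'+\frac{2f}r\Big)^2r^6\,dr-2(1-d)^5f(1-d)^2 .
\]
On $[1-d,1]$ we have $f^2\leq d\int_{1-d}^1f'^2\,dr$. By \eqref{eq:mass}, the contribution of $(0,1)$ to the integral is therefore at least
\[
\int_0^{1-d}\Big(f'+\frac{2f}r\Big)^2r^6\,dr+(2^{-6}-Cd)\int_{1-d}^1f'^2\,dr,
\]
with $C$ independent of $d$. For small $d$ this is positive unless $f=0$ on $(0,1)$. The same holds on $(1,2)$. Thus the radial functions contribute at most one non-positive eigenvalue, and the total is at most $7+1+1=9$.

We now fix $d$. We give $\bT^{m-7}$ a flat metric so small that its first non-zero eigenvalue exceeds the absolute value of the lowest eigenvalue of $Q_0$. Let $g_0$ be the product metric on $M$. The form $Q_0$ on $M$, defined by the same formula, still has at most nine non-positive eigenvalues. By \eqref{eq:Gar}, there are $c_0>0$ and a subspace $\mathcal X\subset H^1(M)$ of codimension at most nine such that
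\be\label{eq:X}
Q_0(f)\geq c_0\|f\|_{H^1}^2\qquad\text{for all }f\in\mathcal X .
\ee

\medskip
\noindent{\it Step 3: The map and the metric.}
On $\{r\leq1/2\}$ we take $u$ and $A$ from Proposition \ref{prop:glue} for the set $K$. On $\{r\geq3/2\}$ we take them from the same proposition for the empty set, with $2-r$ in place of $r$. We use the same $\eps$, and $\tau<1/4$, on both sides. For $1/4<r\leq1$ set
\[
u=\Pi\big(u_*+\eps\psi Ye_8+\chi_1(r)(u_\eps-u_*-\eps r^\beta Ye_8)\big),
\]
where $\chi_1$ is a cut-off function equal to $1$ for $r\leq1/2$ and to $0$ for $r\geq3/4$. We extend this definition evenly across $r=1$. The definitions agree on the overlaps.

On the neck $\mathcal N=\{1/4<r<7/4\}$ we have $u=u_*+\eps\psi Ye_8+O(\eps^2)$. Here and below, the errors on $\mathcal N$ are measured in every $C^j$. We apply Lemma \ref{lem:metric} on $\mathcal N$ with $V_0=|\nabla u|^2+V_1$. Its hypotheses hold for small $\eps$, and $\Phi^2+|\nabla\Phi|^2\geq C^{-1}\eps^2$, because $Y$ and $\nabla Y$ have no common zero. By \eqref{eq:psi}, $\Delta\Phi+V_0\Phi=O(\eps^2)$. Hence $s=O(1)$, while $\sigma$ and $V-V_0$ are $O(\eps)$. By \eqref{eq:b} and \eqref{eq:divest}, $b'$ and $b''$ are $V_1+O(\eps)$. Therefore
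\be\label{eq:neck}
A=A_0+O(\eps),\qquad V_u=6a^{-2}+V_1+O(\eps)\qquad\text{on }\mathcal N .
\ee
Moreover $A=I$ on $\mathcal N\cap\{|r-1|>1/2\}$, so the definitions of $A$ agree as well. We obtain a smooth positive definite field $A$ on $M$, and a metric $g$ by \eqref{eq:gA}. The map $u$ is weakly harmonic for $g$ and smooth outside $\Sigma=\{o\}\times K$.

We record two properties of $u$. The first is that, outside $\Sigma$,
\be\label{eq:stress}
\text{the largest eigenvalue of $\Gamma_u$ is strictly less than }V_u/2 .
\ee
Off $\mathcal N$ this is contained in Proposition \ref{prop:glue}. On $\mathcal N$, the matrix $\Gamma_u$ is within $O(\eps)$ of
\[
a^{-2}(I_7-\omega\otimes\omega)+V_1\Big[\tfrac12(|\omega'|^2I_3-\omega'\otimes\omega')\oplus\tfrac13(|\omega''|^2I_4-\omega''\otimes\omega'')\Big],
\]
extended by zero to $\R^8$. This matrix has trace $6a^{-2}+V_1$, and its eigenvalues are at most $a^{-2}+V_1/2$. So \eqref{eq:stress} holds for small $\eps$. In particular $du\neq0$ outside $\Sigma$. Since $u(\cdot,y)=u_\eps$ near $o$ for $y\in K$, the measure
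\[
\mu_u=|du|_g^2\,dv_g=V_u\,dv_{g_0}
\]
has the properties stated in point 2 of the theorem.

The second property is
\be\label{eq:l1}
\lambda_1(\mu_u)\geq1 .
\ee
By Proposition \ref{prop:glue}, \eqref{eq:Gar} and \eqref{eq:neck}, the form $Q$ of \eqref{eq:diff} is continuous on $H^1(M)$, and $Q(f)\geq Q_0(f)-C\eps\|f\|_{H^1}^2$ once $\tau$ is small. By \eqref{eq:X}, we can fix $\eps$ and $\tau$ so that $Q$ is positive definite on $\mathcal X$. The components $u_1,\dots,u_8$ lie in the kernel of $Q$. They are linearly independent, as one sees on $\{r=1\}$. Also $Q(1)<0$. Suppose that $\int f\,d\mu_u=0$ and $Q(f)<0$. Then $f$ is $Q$-orthogonal to $1$, so $1,f,u_1,\dots,u_8$ span a ten-dimensional space on which $Q\leq0$. This space meets $\mathcal X\setminus\{0\}$, a contradiction. This proves \eqref{eq:l1}.

\medskip
\noindent{\it Step 4: Maximality and uniqueness.}
We combine Hersch's balancing argument \cite{He} with an inequality due to El Soufi \cite{ES} for smooth maps, which we check in our setting. Let $\mu$ be admissible in \eqref{eq:V1}. By approximation,
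\be\label{eq:Poinc}
\lambda_1(\mu)\int_M(f-\bar f)^2\,d\mu\leq\int_M|df|_g^2\,dv_g\qquad\text{for all }f\in H^1\cap L^\infty(M),
\ee
where $\bar f$ is the $\mu$-average of $f$. As $du\neq0$ almost everywhere, the image of $\mu$ under $u$ has no atoms. Hersch's lemma states that a finite measure without atoms on a sphere can be given zero centre of mass by a conformal diffeomorphism. So there is a conformal diffeomorphism $\gamma$ of $\bS^7$ with $\int\gamma\circ u\,d\mu=0$. Its conformal factor at $z\in\bS^7$ is $\sqrt{1-|p|^2}/(1+p\cdot z)$, for some $p\in\R^8$ with $|p|<1$.

Set $f=p\cdot u$. Applying \eqref{eq:Poinc} to the components of $\gamma\circ u$ gives
\[
\lambda_1(\mu)\mu(M)\leq\int_M\frac{1-|p|^2}{(1+f)^2}\,d\mu_u .
\]
Testing \eqref{eq:HM} with $p/(1+f)$ gives
\[
\int_M\frac f{1+f}\,d\mu_u=-\int_M\frac{\Gamma_up\cdot p}{(1+f)^2}\,dv_{g_0}.
\]
Let $p^\top=p-fu$. Then $\Gamma_up\cdot p=\Gamma_up^\top\cdot p^\top$, because $\Gamma_uu=0$. We also have $(1+f)^2-(1-|p|^2)=2f(1+f)+|p^\top|^2$. Combining these relations with \eqref{eq:stress}, we find
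\be\label{eq:max}
\mu_u(M)-\lambda_1(\mu)\mu(M)\geq\int_M\frac{V_u|p^\top|^2-2\,\Gamma_up^\top\cdot p^\top}{(1+f)^2}\,dv_{g_0}\geq0 .
\ee
By \eqref{eq:l1} and \eqref{eq:max}, $\mu_u$ is a maximiser and $\mathcal V_1(M,g)=\mu_u(M)$.

Suppose now that $\mu$ is any maximiser. The last inequality in \eqref{eq:max} is strict unless $p=0$. So $\gamma$ is an isometry, $\int u\,d\mu=0$, and each $u_i$ gives equality in \eqref{eq:Poinc}. Taking the first variation, we obtain
\[
\int_M\langle du,d\zeta\rangle_g\,dv_g=\lambda_1(\mu)\int_Mu\cdot\zeta\,d\mu\qquad\text{for all }\zeta\in H^1\cap L^\infty(M;\R^8).
\]
The choice $\zeta=\varphi u$ with $\varphi\in C^\infty(M)$ shows that $\lambda_1(\mu)\mu=\mu_u$. This proves point 1.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:U}]
In the variable $t=\log r$, the harmonic map equation for $U$ reads
\[
\ddot\theta+5\dot\theta=6\sin\theta\cos\theta .
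\]
The origin is a saddle with exponents $1$ and $-6$. We take the solution on its unstable manifold for which $e^{-t}\theta\to1$ and $e^{-t}\dot\theta\to1$ as $t\to-\infty$. It is defined for all $t$. The corresponding map $U$ is locally Lipschitz and weakly harmonic in $\R^7$, hence smooth.

As long as $0<\theta<\pi/2$, set
\[
\kappa=\frac{\dot\theta}{\sin\theta\cos\theta}=\frac d{dt}\log\tan\theta .
\]
Then $\kappa\to1$ as $t\to-\infty$, and
\[
\dot\kappa=(2-\kappa)(3-\kappa)-2\kappa^2\cos^2\theta .
\]
The right hand side is positive at $\kappa=1/2$ and negative at $\kappa=2$. Hence $1/2<\kappa<2$. It follows that $\theta$ stays in $(0,\pi/2)$ for all $t$, and that $\cos\theta\leq Ce^{-t/2}$. The positive function $z=2-\kappa$ satisfies $\dot z\leq-z+8\cos^2\theta$, so it is integrable on $(0,\infty)$. Therefore $\tan\theta\asymp r^2$ for $r\geq1$, while $\tan\theta\asymp r$ for $r\leq1$. This gives the first two estimates. The third is $0<\kappa<2$, and the fourth follows from it and the equation.
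\end{proof}

\end{document}
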